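\documentclass[a4paper,12pt]{amsart}

\title{The group of units of the Promislow group ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{parskip}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{rmk}{Remark}
\newtheorem{qn}{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Kl}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\gen}[1]{\langle #1 \rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\begin{abstract}
The Promislow group $P$ is the torsion-free group for which the unit conjecture was first disproved.
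We determine the group of units of its group ring, up to isomorphism, over every field and over the integers.
Modulo scalars, the trivial units always form a free factor.
Over $\Z$ the complementary factor is free of infinite rank; over $\F_2$ it is a free product of infinitely many copies of each of $\Z$, $\Z^2$ and the Klein bottle group.
\end{abstract}

\maketitle

\section{Introduction}

The unit conjecture of Higman and Kaplansky asserted that the group ring of a torsion-free group has only \emph{trivial} units, the scalar multiples of group elements.
Gardam \cite{Gardam21} refuted it over $\F_2$ using the Promislow group
\[
P = \langle\, a, b \mid b^{-1}a^2b = a^{-2},\ a^{-1}b^2a = b^{-2} \,\rangle ,
\]
and non-trivial units are now known in $K[P]$ for every field $K$, and in $\Z[P]$.
The conjecture having failed, one wants to know what the group of units actually is.
Gardam showed that $\F_2[P]^\times$ is torsion-free and linear, is not finitely generated, and has non-abelian free subgroups.
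He raised the problem of determining all the units, expecting it to be extremely difficult \cite[\S4]{Gardam21}.

We determine the isomorphism type of the group of units, and the position of the trivial units inside it.
The answer depends on the field, though only slightly.
Call a root of unity $\zeta$ in an algebraic closure of $K$ \emph{reciprocal} if $\zeta$ and $\zeta^{-1}$ have the same minimal polynomial over $K$.
Write $\Kl$ for the fundamental group of the Klein bottle and $F_\infty$ for the free group of countably infinite rank.

\begin{thm}\label{thm:main}
Let $K$ be a field. Then
\[
K[P]^\times = K^\times \times (P * W),
\]
where the subgroup $W$ is a free product of countably infinitely many copies of
\begin{enumerate}
\item $\Z$, if every root of unity is reciprocal;
\item $\Z * \Z^2$, if every root of unity of odd order is reciprocal but some root of unity is not;
\item $\Z * \Z^2 * \Kl$, if some root of unity of odd order is not reciprocal.
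\end{enumerate}
Moreover $\Z[P]^\times = \{\pm 1\} \times (P * F_\infty)$.
\end{thm}

The fields $\Q$ and $\R$ are of type (1), the field $\Q(i)$ is of type (2), and $\C$ is of type (3).
Every field of characteristic $p>0$ is of type (3), as one sees from a root of unity of order $p^2+p+1$.
In particular
\[
\F_2[P]^\times \;\cong\; P * \Z * \Z^2 * \Kl * \Z * \Z^2 * \Kl * \cdots .
\]

Thus non-trivial units are abundant, but they satisfy no relations with the trivial ones, and the ring remembers its group basis up to conjugacy and scalars.

\begin{cor}\label{cor:rigid}
Let $k$ be a field or $\Z$.
\begin{enumerate}
\item For every non-trivial unit $\alpha \in k[P]$ we have $\gen{P,\alpha} = P * \gen{\alpha}$.
\item Every $k$-algebra automorphism of $k[P]$ is given on $P$ by $g \mapsto \chi(g)\, u^{-1}\phi(g)u$, for a homomorphism $\chi\colon P \to k^\times$, an automorphism $\phi$ of $P$ and a unit $u$.
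\item In the group of units of $\Z[P]$ of augmentation $1$, the subgroup $P$ has a normal complement that is a free group.
\end{enumerate}
\end{cor}

Section~\ref{section:background} describes earlier work and the method.
The proofs occupy Section~\ref{section:units}: we let the units act on a tree, extract a free product decomposition, restrict the possible factors, and then construct all those that remain possible.
Section~\ref{section:discussion} contains some questions.

\begin{rmk}
The free factors are obtained from an action on a tree, and the proof does not list generators for $W$.
No computer calculation is involved.
\end{rmk}

\section{Background}\label{section:background}

The group $P$ is the fundamental group of the Hantzsche--Wendt flat $3$-manifold, and Promislow showed that it does not have unique products \cite{Promislow88}.
Gardam's unit was followed by units in every positive characteristic \cite{Murray21} and over $\C$ \cite{Gardam23}.
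Higman's original problem over $\Z$ was settled by O'Neill and Astra \cite{ONeillAstra26}, and Bartholdi and Mikhailov gave a short construction of an integral unit \cite{BartholdiMikhailov26}.
Other recent work concerns the symmetries of the known units \cite{Bartholdi23} and units supported in small balls \cite{DLNV26,Tabei26}.
All we need from these constructions is the following statement, which is contained in the theorem of \cite{BartholdiMikhailov26}:
\begin{equation}\label{eq:exists}
\text{for every field $K$, the ring $K[P]$ has a non-trivial unit.}
\end{equation}
For $K=\F_2$ this is the main theorem of \cite{Gardam21}.
We also use that $K[P]$ has no zero divisors, as holds for all torsion-free elementary amenable groups \cite[Theorem 1.4]{KLM88}.

The closest precedent for Theorem~\ref{thm:main} is Mirowicz's description of the units of $\F_2[D_\infty]$ in terms of a free product \cite{Mirowicz91}, on which Gardam's structural results rest.
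There the units come from elements of order two in the group.

Our starting point is that $P$ maps onto $D_\infty$ with kernel $\Z^2$.
After inverting the non-zero elements of $K[\Z^2]$, the group ring becomes a coproduct of two division rings, whose units are known by work of Cohn \cite{Cohn60}.
Craven and Pappas used the resulting factorization of units, their splitting theorem, to exclude short units in $K[P]$ \cite{CravenPappas13}.
It is hard to decide when the denominators in such a factorization cancel, and we avoid that question.
Instead we regard the factorization as an action on a tree and study the stabilizers.
They turn out to be virtually conjugate to groups of trivial units, by elements of the division ring of fractions.
Classifying them is then a local problem about lattices over discrete valuation rings.
To produce examples we conjugate a unit satisfying a congruence by an element whose denominator the congruence absorbs; this device is also at the heart of \cite{BartholdiMikhailov26}, where it is credited to \cite{ONeillAstra26}.

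\section{The group of units}\label{section:units}

\subsection{Setup}

We write $t^g = g^{-1}tg$.
Put $c = ab$, $x = a^2$, $y = b^2$ and $z = c^2$.
Then $T = \gen{x,y,z} \cong \Z^3$ is normal in $P$, and we represent the elements of $Q = P/T \cong \Z/2\times\Z/2$ by $1,a,b,c$.
Each of $a,b,c$ fixes its own square and inverts the other two of $x,y,z$; see \cite[\S3.1]{Gardam21}.

Fix a field $K$ and set
\[
R = K[P], \qquad S = K[T], \qquad C = S^Q, \qquad L = K(x,y,z).
\]
The domain $R$ is a finitely generated module over the central noetherian ring $C$.
Its division ring of fractions is $D = L \oplus La \oplus Lb \oplus Lc$, with centre $L^Q$.
For $s \in \{a,b,c\}$ let $D_s = L \oplus Ls$, a quaternion division algebra.
Let $\varepsilon$ be the augmentation and $U$ the group of units of $R$ of augmentation $1$, so that $R^\times = K^\times \times U$.

The following observations will be used throughout.
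\begin{itemize}
\item The centralizer in $D$ of a subset of $L$ is the sum of the $Lg$ over those $g \in Q$ that fix it pointwise, and the normalizer of $L$ is $\bigcup_g L^\times g$.
So the centralizer of $1 \neq t \in T$ is $L$ or some $D_s$.
A subgroup of $T$ of rank at least $2$ has centralizer $L$ and generates $L$ over $L^Q$.
\item An element of $L$ that is integral over $C$ lies in $S$.
So if an element of $L$ is conjugate in $D$ to a unit of $R$, it lies in $S^\times = K^\times T$.
\item For $\lambda\in K^\times$ and $t \in T$, every conjugate of $\lambda t$ in $D$ is a root of $\prod_{g \in Q}(X - \lambda t^g) \in C[X]$.
So elements of $T$ that are conjugate in $D$ lie in one $Q$-orbit, and an element of $R$ conjugate to $\lambda t$ has augmentation $\lambda$.
\end{itemize}

The first lemma is standard.

\begin{lem}\label{lem:basic}
The group $U$ is torsion-free and countable. If $K = \Q$ then $U \subseteq \Z[P]$.
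\end{lem}

\begin{proof}
If $u \in U$ has finite order then $K[u]$ is a finite-dimensional domain, hence a field.
So $\varepsilon$ is injective on it and $u = 1$.

Let $v$ be a valuation of $K$, and for $u \in R$ let $v(u)$ be the least value of a coefficient.
The group ring of $P$ over the residue field is a domain, so $v(u) + v(u^{-1}) = 0$ for $u \in U$.
Both terms are at most $v(\varepsilon(u)) = 0$, so both vanish.
Thus the coefficients of $u$ lie in every valuation ring of $K$, and are therefore integral over the prime ring.
\end{proof}

\subsection{An action on a tree}

The subgroup $\gen{x,y}$ is normal in $P$ with quotient $D_\infty$, and the alternating words in $a$ and $b$ form a transversal.
Let $E = K(x,y)$ and let $\Lambda = ER \subseteq D$.
This is a ring with the alternating words as an $E$-basis, and it contains the division rings $H_a = E \oplus Ea \subseteq D_a$ and $H_b = E \oplus Eb \subseteq D_b$.
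We include the short proof of the special case of Cohn's theorem that we need.

\begin{lem}\label{lem:amalgam}
We have $\Lambda^\times = H_a^\times *_{E^\times} H_b^\times$.
\end{lem}

\begin{proof}
The \emph{length} of a non-zero element of $\Lambda$ is the greatest length of a word occurring in it.
An alternating product of $n$ elements of $H_a \setminus E$ and $H_b \setminus E$ has length $n$, so the amalgam embeds in $\Lambda^\times$.

Suppose that $\alpha\beta = 1$, where $\alpha$ and $\beta$ have lengths $n,m \geq 1$.
If both words of length $n$ occurred in $\alpha$, then one of them followed by a word of length $m$ from $\beta$ would give a term of length $n+m$ in $\alpha\beta$, which no other term could cancel.
So only one occurs, say the one ending in $a$.
Let $w_i$ be the word of length $i$ not ending in $a$.
Then $\alpha = \sum_{i<n} w_i h_i$ with $h_i \in H_a$ and $h_{n-1} \neq 0$, and $\alpha h_{n-1}^{-1}$ has length $n-1$.
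By induction $\alpha$ lies in the amalgam.
\end{proof}

Hence $U \leq \Lambda^\times$ acts without inversions on the Bass--Serre tree $\cT$ of this amalgam \cite{Serre80}.
Every vertex stabilizer in $U$ lies in a conjugate of $D_a$ or $D_b$.
As usual, an element is \emph{elliptic} if it fixes a vertex.

\subsection{Toral subgroups}

Call an element or subgroup of $U$ \emph{toral} if it is conjugate in $D^\times$ into $T$.

\begin{lem}\label{lem:toral}
Let $s \in \{a,b,c\}$ and $\gamma \in D^\times$.
The toral elements of $U \cap \gamma^{-1}D_s\gamma$ form a toral subgroup, of index at most $2$.
\end{lem}

\begin{proof}
The three cases are alike, so let $s=a$.
The element $w = f_0 + f_1a$ of $D_a$, where $f_0,f_1 \in L$, has reduced trace and norm
\[
\tr w = f_0 + f_0^a, \qquad \nr w = f_0f_0^a - x f_1f_1^a .
\]
Let $\ord_0$ and $\ord_\infty$ be the orders of vanishing at $x=0$ and $x=\infty$ on $L = K(y,z)(x)$.
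The two terms of $\nr w$ have orders of opposite parity, so
\begin{align*}
v_0(w) &:= \ord_0 \nr w = \min(2\ord_0 f_0,\ 2\ord_0 f_1 + 1), \\
v_\infty(w) &:= \ord_\infty \nr w = \min(2\ord_\infty f_0,\ 2\ord_\infty f_1 - 1)
\end{align*}
are valuations on $D_a$.
The residue map of $v_0$ is $\rho(w) = f_0|_{x=0} \in K(y,z)$.

Let $\Gamma$ be the ring generated by $D_a \cap \gamma R\gamma^{-1}$ and $x^{\pm1}$.
Since $x^{\pm 1}$ are central in $D_a$ and integral over $C$, the ring $\Gamma$ is a finitely generated $C$-module.
So traces and norms of its elements lie in $S$.
If $w \in \Gamma^\times$ then $\nr w$ is a unit of $S$ fixed by $a$, hence of the form $\lambda x^j$, and $v_0(w) = j = -v_\infty(w)$.

Consider the subring $\Gamma_0 = \{ w \in \Gamma : v_0(w) \geq 0,\ v_\infty(w) \geq 0\}$.
For $w \in \Gamma_0$ the Laurent polynomials $\tr w$ and $\nr w$ have no pole at $x = 0$ or $x=\infty$, so they do not involve $x$.
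Hence $\rho(w)$ has the same trace and norm as $w$.
In particular $\rho$ is injective on $\Gamma_0$, which is therefore commutative.

We claim that $\Gamma_0$ is conjugate into $L$ by an element of $D_a^\times$.
This is clear if $\Gamma_0$ is central in $D_a$.
Otherwise choose a non-central $w \in \Gamma_0$.
It has the same minimal polynomial as $\rho(w)$ over the centre of $D_a$, so the two are conjugate by the Skolem--Noether theorem.
The centralizer of $\rho(w)$ in $D_a$ is $L$, which proves the claim.

The units of $\Gamma$ with $v_0$ even form the group $\gen{x}\Gamma_0^\times$, which is thus conjugate into $L$.
So the $u \in U \cap \gamma^{-1}D_a\gamma$ with $v_0(\gamma u\gamma^{-1})$ even form a toral subgroup of index at most $2$.

It remains to see that $v_0(w)$ is even whenever $w \in D_a$ is conjugate in $D$ to some $t \in T$.
This is clear if $w$ is central in $D_a$.
Otherwise its minimal polynomial over the centre of $D_a$ is quadratic and divides $\prod_g (X - t^g)$.
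Its roots are then $t'$ and $(t')^a$ for some $t' \in T$, and their product is an even power of $x$.
\end{proof}

If $u \neq 1$ is toral, then its centralizer lies in a conjugate of some $D_s$.
By Lemma~\ref{lem:toral}, the toral elements commuting with $u$ form a toral subgroup, and it is the unique maximal toral subgroup containing $u$.
For a maximal toral subgroup $A \neq 1$, let $M(A)$ be its normalizer in $U$.
For example, $T$ is maximal toral and $M(T) = P$, because a unit of $R$ lying in some $Lg$ is trivial.

Each element of $A$ has at most four conjugates in $A$, so the centralizer of $A$ has finite index in $M(A)$.
This centralizer contains $A$ with index at most $2$.
Thus $M(A)$ is torsion-free and contains $A$ with finite index.
It follows that $M(A) \cong \Z$ if $A$ has rank $1$, and that $M(A) \cong \Z^2$ or $\Kl$ if $A$ has rank $2$.

\begin{lem}\label{lem:freeproduct}
The group $U$ is the free product of a free group and of groups $M(A)$, one for each conjugacy class of maximal toral subgroups $A$ that contain a non-trivial elliptic element.
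Every class of rank at least $2$ occurs, and $P$ may be taken as one of the factors.
\end{lem}

\begin{proof}
Let $\cT_A$ be the union of the fixed subtrees of the non-trivial elliptic elements of $A$.
Commuting elliptic elements have a common fixed vertex, so $\cT_A$ is a subtree if it is not empty.
It is not empty when $A$ has rank at least $2$, since a group acting freely on a tree is free.

By Lemma~\ref{lem:toral}, the toral elements fixing a given vertex commute.
So the subtrees $\cT_A$ are pairwise disjoint, and the setwise stabilizer of a non-empty $\cT_A$ is $M(A)$.
By the same lemma the square of an elliptic element is toral, so every vertex or edge with non-trivial stabilizer lies in some $\cT_A$.

Collapse each $\cT_A$ to a point.
We obtain a tree on which $U$ acts with trivial edge stabilizers, and whose non-trivial vertex stabilizers are the groups $M(A)$ with $\cT_A \neq \emptyset$.
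The structure theorem for groups acting on trees \cite[\S I.5]{Serre80} gives the decomposition.
\end{proof}

\subsection{Lattices}

View $D$ as a right $L$-vector space with basis $1,a,b,c$.
Left multiplication by $t \in T$ is diagonal, since $tg = gt^g$.
For $\gamma \in D^\times$ and a prime $\pi$ of $S$, with local ring $S_\pi$, define the lattice
\[
\cL_\pi(\gamma) = \gamma R S_\pi .
\]
The right $S$-module $\gamma R$ is free, so it is the intersection of these lattices.
For $\delta \in D^\times$, the conjugate $\gamma^{-1}\delta\gamma$ is a unit of $R$ if and only if $\delta\gamma R = \gamma R$.
Call a lattice \emph{diagonal} if it is the sum of its intersections with the four lines $gL$.

\begin{lem}\label{lem:local}
Let $B \leq T$ have rank at least $2$ and preserve $\gamma R$.
Suppose that $\cL = \cL_\pi(\gamma)$ is not diagonal.
Then $B$ has rank $2$, and there is $s \in \{a,b,c\}$ such that:
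\begin{enumerate}
\item for some $g \in Q$, the prime $\pi$ divides $t^{gs} - t^g$ for all $t \in B$;
\item $\cL$ is the sum of its intersections with the two planes of the form $gD_s$;
\item up to a unit $\pi = p(w)$, where $w \in T$ is not a proper power and is inverted by $s$, and $p$ is the minimal polynomial of a non-reciprocal root of unity.
\end{enumerate}
\end{lem}

\begin{proof}
For $g,h \in Q$ write $g \sim h$ if $t^g \equiv t^h \pmod \pi$ for all $t \in B$.
If $g \not\sim h$, the $S_\pi$-algebra of diagonal matrices generated by $B$ has an element with entries $1$ at $g$ and $0$ at $h$.
Multiplying these, we find $e_g$ with entry $1$ at $g$ and entries $0$ outside the class $I$ of $g$.
Then $1 - \prod_{g \in I}(1-e_g)$ is the coordinate projection onto $I$.
So $\cL$ splits according to the equivalence classes, and as it is not diagonal we have $g \sim gs$ for some $g$ and some $s \neq 1$.
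This is (1).

The elements $t^{gs}/t^g$ with $t \in B$ form a group of rank at least $\operatorname{rank} B - 1$, on which $s$ acts by inversion.
Its elements are congruent to $1$ modulo $\pi$.
If $w \in T$ is not a proper power, each prime factor of $w^m - 1$ is of the form $p(w)$ with $p$ the minimal polynomial of a root of unity, and such a factor determines $\gen{w}$.
Hence $B$ has rank $2$ and $\pi = p(w)$ with $w^s = w^{-1}$.
No class has three elements, since $w$ cannot be inverted by all of $a,b,c$.
This gives (2).

Suppose finally that the roots of $p$ are reciprocal.
Then $\pi^s$ is an associate of $\pi$, so $\mathcal{O} = S_\pi \oplus sS_\pi$ is a subring of $D_s$ and $\cL$ is a right $\mathcal{O}$-module.
As $\pi$ involves only the two variables inverted by $s$, the residue field of $S_\pi$ is a rational function field $k_1(s^2)$.
The ring $\mathcal{O}/\mathcal{O}\pi$ is a central localization of a skew Laurent polynomial ring in $s$ over $k_1$.
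It is therefore a domain, and being finite-dimensional over $k_1(s^2)$ it is a division ring.
By Nakayama's lemma every element of $\mathcal{O} \setminus \mathcal{O}\pi$ is a unit, so every lattice in $D_s$ that is a right $\mathcal{O}$-module has the form $\mathcal{O}\pi^i$.
Applying this to $g^{-1}(\cL \cap gD_s)$ for both planes shows that $\cL$ is diagonal, a contradiction.
\end{proof}

\begin{lem}\label{lem:restrict}
Let $A = \gamma^{-1}B\gamma$, with $B \leq T$, be a maximal toral subgroup of rank at least $2$ that is not conjugate to $T$ in $U$.
\begin{enumerate}
\item The rank of $A$ is $2$, some $\cL_\pi(\gamma)$ is not diagonal, and some root of unity is not reciprocal.
\item If $M(A) \cong \Kl$, then $\gamma M(A)\gamma^{-1}$ contains an element $\delta \in L^\times r$, for some $r \in \{a,b,c\}$, with $\delta^2 = r^{2j}$ and $j$ odd.
Every prime $\pi$ for which $\cL_\pi(\gamma)$ is not diagonal divides $r^{4j} - 1$, and some root of unity of odd order is not reciprocal.
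\end{enumerate}
\end{lem}

\begin{proof}
Suppose that all the $\cL_\pi(\gamma)$ are diagonal.
Then $\gamma R$ is the sum of its intersections with the $Lg$.
The summand $\gamma R \cap L$ is a projective module of rank one over the unique factorization domain $S$, so it equals $fS$ for some $f \in L^\times$.
Then $\gamma R = fR$, so $\gamma = fu$ with $u \in R^\times$ and $A \leq u^{-1}Tu$, contrary to hypothesis.
Now (1) follows from Lemma~\ref{lem:local}.

If $M(A) \cong \Kl$, some element $\gamma^{-1}\delta\gamma$ of $M(A)$ does not centralize $A$.
As $\delta$ normalizes $B$ it normalizes $L$, so $\delta = fr$ with $f \in L^\times$ and $r \in \{a,b,c\}$.
Then $\delta^2 = ff^r r^2$ lies in $L$, hence in $T$, and by maximality in $B$.
It is fixed by $r$ and has odd order of vanishing at $r^2 = 0$, so $\delta^2 = r^{2j}$ with $j$ odd.

Let $\cL_\pi(\gamma)$ be non-diagonal, and let $s$ be as in Lemma~\ref{lem:local}.
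Suppose that $s = r$.
Then $\delta$ preserves each plane $gD_s$, and $\delta^2$ acts on it as the scalar $s^{\pm 2j}$, which is not a square in the residue field $k_1(s^2)$.
So the algebra generated by $\delta$ over $S_\pi$, acting on this plane, is a discrete valuation ring with uniformizer $\pi$, and the plane is one-dimensional over its field of fractions.
The $\delta$-invariant lattices in the plane are then the multiples of $gS_\pi \oplus \delta gS_\pi$ by powers of $\pi$.
This makes $\cL_\pi(\gamma)$ diagonal, so in fact $s \neq r$.

Thus $s$ inverts $r^{2j} \in B$, and Lemma~\ref{lem:local}(1) shows that $\pi$ divides $r^{4j} - 1$.
By Lemma~\ref{lem:local}(3) there is a non-reciprocal $\zeta$ with $\zeta^{2j} = 1$.
One of $\pm\zeta$ has odd order, and neither is reciprocal.
\end{proof}

\subsection{Constructing free factors}

Let $\zeta$ be a root of unity of order $n > 2$.
From now on $\pi \in K[y]$ is its minimal polynomial, and $\nu$ is the minimal polynomial of $\zeta + \zeta^{-1}$ evaluated at $y + y^{-1}$.
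Thus $\nu$ is central in $R$, divides $y^n - 1$ and is coprime to $y^2 - 1$.
Up to a unit, $\nu = \pi$ if $\zeta$ is reciprocal, and otherwise $\nu = \pi\pi^a$ is a product of two distinct primes.

For $k \geq 1$ let $U_k = U \cap (1 + \nu^kR)$.
The map $\alpha \mapsto \alpha - 1$ embeds $U_k/U_{k+1}$ in the additive group $\nu^kR/\nu^{k+1}R$, compatibly with conjugation by $U$.
The following lemma is one of the two places where we use \eqref{eq:exists}.

\begin{lem}\label{lem:leading}
There are $k \geq 1$, $\alpha \in U$ and $f \in S$ not divisible by $\pi$, such that
\begin{equation}\label{eq:alpha}
\alpha \equiv 1 + \nu^k f a \pmod{\nu^{k+1}R}.
\end{equation}
\end{lem}

\begin{proof}
Take $u \in U \setminus P$ and put $\beta = u^{-1}y^nu \in U_1$.
If the toral element $\beta$ commuted with $y$ it would lie in $T$.
Then $u^{-1}Tu = T$ by uniqueness of maximal toral subgroups, so that $u \in P$.
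Hence the component $\beta_1$ of $\beta$ in $Sa \oplus Sc$ is non-zero.
Let $k \geq 1$ be maximal with $\beta_1 \in \nu^kR$.
Then
\[
y\beta y^{-1}\beta^{-1} = 1 + (y^2-1)\beta_1\beta^{-1} \equiv 1 + \nu^k(f_a a + f_c c) \pmod{\nu^{k+1}R},
\]
where $f_a, f_c \in S$ are not both divisible by $\nu$.
The automorphism $a \mapsto ab$, $b \mapsto b$ of $P$ fixes $\nu$ and exchanges the cosets $Ta$ and $Tc$, so we may assume that $\nu \nmid f_a$.
Conjugating by $a$ if necessary, we may assume that $\pi \nmid f_a$.
Now $z(f_aa + f_cc)z^{-1} = z^2f_aa + f_cc$, so taking a commutator with $z$ gives \eqref{eq:alpha} with $f = (z^2-1)f_a$.
\end{proof}

Fix this $k$.
The set of $f \in S$ for which \eqref{eq:alpha} has a solution $\alpha \in U$ is an additive group, closed under multiplication by $z^2$.

\begin{lem}\label{lem:ranktwo}
Suppose that $\zeta$ is not reciprocal.
Let $\alpha$ and $f$ be as in Lemma~\ref{lem:leading} and put $\gamma = \alpha\pi^{k+1}$.
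Then the stabilizer of $\gamma R$ in $T$ is
\[
B = \{ x^iy^j : i,j \in \Z,\ \zeta^{2j} = 1 \},
\]
and $A = \gamma^{-1}B\gamma$ is a maximal toral subgroup.
One can choose $\alpha$ so that $M(A) \cong \Z^2$.
If $n$ is odd, one can also choose $\alpha$ so that $M(A) \cong \Kl$.
\end{lem}

\begin{proof}
The group $U_{k+1}$ preserves $\pi^{k+1}R$, because $\nu^{k+1}R \subseteq \pi^{k+1}R$.
So $g \in P$ preserves $\gamma R$ whenever it commutes with $\pi$ and commutes with $\alpha$ modulo $U_{k+1}$.
This holds for $t = x^iy^j \in B$, as $t(fa)t^{-1} = y^{2j}fa \equiv fa \pmod \nu$.

Since $\pi^a$ is a unit of $S_\pi$, the lattice $\pi^{k+1}RS_\pi$ has basis $\pi^{k+1}, b\pi^{k+1}, a, ab$.
By \eqref{eq:alpha} it follows that $\cL = \cL_\pi(\gamma)$ has basis
\[
\pi^{k+1}, \quad b\pi^{k+1}, \quad a + h, \quad (a+h)b, \qquad \text{where } h = \nu^k f x .
\]
Here $h$ has $\pi$-adic order exactly $k$, so $\cL$ is not diagonal.
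For $t \in T$ we have $t(a+h) = (a+h)t^a + h(t - t^a)$.
If $t$ preserves $\cL$ then $\pi$ divides $t - t^a$, which means that $t \in B$.
Thus $B$ is the stabilizer.
The centralizer of $A$ in $D$ is $\gamma^{-1}L\gamma$, so $A$ is maximal toral.

Suppose that $M(A) \cong \Kl$, and take $\delta = f'r$ as in Lemma~\ref{lem:restrict}(2).
Since $\pi$ divides $r^{4j}-1$, we have $r = b$.
At each prime other than $\pi$ and $\pi^a$ the lattice of $\gamma$ is that of $1$, so $f'$ is a unit there.
It is also a unit at $\pi$ and $\pi^a$, because $b$ fixes these primes and $f'(f')^b \in T$.
Hence some $tb$ with $t \in T$ preserves $\cL$.
Writing $tba = abt'$ with $t' \in T$, we find
\[
tb(a+h) = (a+h)bt' + b(t^bh - t'h^b),
\]
so $t^bh \equiv t'h^b \pmod{\pi^{k+1}}$.
Therefore the image of $f$ in $S/(\pi) = K(\zeta)[x^{\pm1},z^{\pm1}]$ is invariant, up to a unit, under inverting $x$ and $z$.
This cannot be true of both $f$ and $(1+z^2+z^6)f$, so one of these two choices gives $M(A) \cong \Z^2$.

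Finally let $n$ be odd.
Conjugation by $b^n$ sends $fa$ to $t_0f^ba$ for some $t_0 \in T$ independent of $f$.
Its square acts trivially on $U_k/U_{k+1}$, since $y^n \in U_1$.
So $\alpha \cdot b^n\alpha b^{-n}$ commutes with $b^n$ modulo $U_{k+1}$, and it satisfies \eqref{eq:alpha} with $f + t_0f^b$ in place of $f$.
If $\pi$ divides $f + t_0f^b$, we start from $z^2f$ instead and obtain
\[
z^2f + z^{-2}t_0f^b \equiv (z^2 - z^{-2})f \not\equiv 0 \pmod \pi .
\]
With this choice of $\alpha$ the element $b^n$ preserves $\gamma R$.
A scalar multiple of $\gamma^{-1}b^n\gamma$ then lies in $M(A)$ and inverts $\gamma^{-1}x\gamma$, so $M(A) \cong \Kl$.
\end{proof}

\begin{lem}\label{lem:rankone}
Suppose that $n$ is odd, and that either $\zeta$ is not reciprocal or $K$ has characteristic $0$.
Then there is $\gamma \in \Lambda^\times$ such that $\gamma^{-1}y^n\gamma$ generates a maximal toral subgroup of $U$.
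\end{lem}

\begin{proof}
Let $\eta$ be the power of $\zeta$ with $\eta^2 = \zeta$.
We first find $u \in U$ and divisors $\theta_1, \dots, \theta_m$ of $\nu$ in $K[b^{\pm1}]$ such that $y$ does not preserve $u\theta_1\cdots\theta_mR$.

Suppose that $\zeta$ is not reciprocal, and let $\theta$ be the minimal polynomial of $\eta$, so that $\theta(b)\theta(-b) = \pm\pi$.
By Lemma~\ref{lem:ranktwo} we may take $u = \alpha$ and $m = 2k+2$, with the $\theta_i$ equal to $\theta(b)$ and $\theta(-b)$ alternately.
Left multiplication by $b$ has characteristic polynomial $(X^2-y)(X^2-y^{-1})$, so each $\theta_i$ has determinant $\pm\pi\pi^a$.

Suppose instead that $\zeta$ is reciprocal and $K$ has characteristic $0$.
Put $\tau = b + b^{-1}$, whose square $y + y^{-1} + 2$ is central.
Let $\theta$ be the minimal polynomial of $\eta + \eta^{-1}$, so that $\theta(\tau)\theta(-\tau) = \pm\nu$.
For $u \in U \setminus P$, the element $\beta = u^{-1}yu$ does not lie in $L$, as in the proof of Lemma~\ref{lem:leading}.
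So it does not commute with all three of $\tau$, $x\tau x^{-1} = x^2\tau$ and $z\tau z^{-1} = z^2\tau$.
Replacing $u$ by $ux$ or $uz$ if necessary, we may assume that $\beta$ does not commute with $\tau$.
Write $\beta = \beta_+ + \beta_-$, where $\beta_+$ commutes and $\beta_- \neq 0$ anticommutes with $\tau$.
Then
\[
\theta(\tau)^{-m}\beta\,\theta(\tau)^m = \beta_+ + \beta_- q^m, \qquad \text{where } q = \theta(\tau)/\theta(-\tau).
\]
If these elements all lay in $R$, then $C[q]$ would lie in the finitely generated $C$-module $C + \beta_-^{-1}R$.
So $q$ and its Galois conjugate $q^{-1}$ would be integral over $C$.
But $q + q^{-1} \in K(y)$ has a pole at $y = \zeta$, where exactly one of $\theta(\tau)$ and $\theta(-\tau)$ vanishes because $n$ is odd.
Thus we may take all $\theta_i = \theta(\tau)$, for a suitable $m$.

In either case let $\gamma = \gamma_0\theta_i$, with $\gamma_0 = u\theta_1\cdots\theta_{i-1}$, be the first partial product such that $y$ does not preserve $\gamma R$.
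Then $\gamma \in \Lambda^\times$ and $\beta_0 = \gamma_0^{-1}y\gamma_0 \in R^\times$.
Since $y^n - 1$ is the central element $\nu$ times a Laurent polynomial in $y$, we have $\beta_0^{\pm n} \in 1 + \nu R$.
As $\theta_i$ divides $\nu$, it follows that
\[
v := \gamma^{-1}y^n\gamma = \theta_i^{-1}\beta_0^n\theta_i \in U .
\]

The eigenspaces of left multiplication by $y$ are $V_1 = D_b$ and $V_2 = aD_b$.
Define the \emph{defect} of an $S_\pi$-lattice $\cL$ to be the length of
\[
\cL \big/ \bigl( (\cL \cap V_1) \oplus (\cL \cap V_2) \bigr).
\]
It is unchanged under left multiplication by $D_b^\times$.
If $n \nmid j$, then $y^j - y^{-j}$ is a unit of $S_\pi$, so $y^j$ preserves $\cL$ exactly when the defect is zero.
Now $y$ preserves the lattices of $\gamma$ at all primes other than $\pi$ and $\pi^a$, and right multiplication by $a$ carries $\cL_\pi(\gamma)$ to $\cL_{\pi^a}(\gamma)$.
Hence $\cL_\pi(\gamma)$ has positive defect.
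In the non-reciprocal case it has colength $1$ in $\cL_\pi(\gamma_0)$, which has defect zero, so its defect is exactly $1$.

Let $A = (\gamma')^{-1}B\gamma'$, with $B \leq T$, be the maximal toral subgroup containing $v$.
Replacing $\gamma'$ by $a\gamma'$ if necessary, we have $v = (\gamma')^{-1}y^n\gamma'$.
Thus $\gamma' \in D_b^\times\gamma$, and $\cL' = \cL_\pi(\gamma')$ has the same defect as $\cL_\pi(\gamma)$.
In particular $\cL'$ is not diagonal.

Suppose that $B$ has rank at least $2$.
By Lemma~\ref{lem:local}, $\zeta$ is not reciprocal and $\cL'$ splits along the two planes $gD_s$, with $s = a$ or $s = c$.
Right multiplication by $b$ preserves $\cL'$, $V_1$ and $V_2$, and it exchanges these two planes.
So the defect is even, whereas it is $1$.

Therefore $B = \gen{y^j}$ for some $j$ dividing $n$.
As $y^j$ preserves $\cL'$, which has positive defect, we have $n \mid j$.
Thus $A = \gen{v}$.
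\end{proof}

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:rigid}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:basic}, \ref{lem:freeproduct} and~\ref{lem:restrict}, we have $U = P * W$ where $W$ is a free product of countably many groups isomorphic to $\Z$, $\Z^2$ or $\Kl$.
Moreover $\Z^2$ does not occur for fields of type (1), and $\Kl$ occurs only for fields of type (3).
We show that each permitted factor occurs infinitely often.

The set of elements of $T$ that are conjugate in $D$ to an element of a toral subgroup $A$ depends only on the conjugacy class of $A$.
For the subgroups of Lemmas~\ref{lem:ranktwo} and~\ref{lem:rankone} this set determines the order of $\zeta^2$.
If $\zeta$ is not reciprocal, then neither is any root of unity having $\zeta$ as a power.
So if there is one non-reciprocal root of unity there are such roots of unbounded order, and likewise with the restriction to odd order.
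Lemma~\ref{lem:ranktwo} therefore gives infinitely many factors $\Z^2$ for types (2) and (3), and infinitely many factors $\Kl$ for type (3).

Fields of types (1) and (2) have characteristic $0$, so for every field Lemma~\ref{lem:rankone} applies with infinitely many $n$.
The generator $\gamma^{-1}y^n\gamma$ is elliptic, since $\gamma \in \Lambda^\times$ and $y^n \in E^\times$.
This gives infinitely many factors $\Z$.

Finally, by Lemma~\ref{lem:basic} the rings $\Z[P]$ and $\Q[P]$ have the same units of augmentation $1$, and $\Q$ is of type (1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rigid}]
For (1) it suffices to treat $\alpha \in U \setminus P$, since a relation involving $\alpha$ gives one involving $\alpha/\varepsilon(\alpha)$.
By the Kurosh subgroup theorem $\gen{P,\alpha} = P * H$ for some $H \neq 1$.
Killing $P$ shows that $H$ is cyclic, and it is torsion-free, so $H \cong \Z$.
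The group $P * \Z$ is finitely generated and residually finite, hence Hopfian.
So the natural surjection $P * \gen{\alpha} \to \gen{P,\alpha}$ is injective.

For (2), let $\Phi$ be an automorphism and put $\chi = \varepsilon \circ \Phi|_P$.
Then $g \mapsto \chi(g)^{-1}\Phi(g)$ embeds $P$ in $U$.
The image is freely indecomposable and contains $\Z^3$, so by the Kurosh subgroup theorem it lies in $u^{-1}Pu$ for some $u \in U$.
It spans $k[P]$, so it equals $u^{-1}Pu$.

For (3), the kernel of the retraction $P * F_\infty \to P$ is a free product of conjugates of $F_\infty$.
\end{proof}

\section{Discussion}\label{section:discussion}

Theorem~\ref{thm:main} identifies the group of units but leaves open the problem of finding an economical generating set.
The factors $M(A)$ are generated by roots of conjugates of trivial units, the conjugation taking place in the division ring of fractions.
We do not know whether anything else is needed, that is, whether the free group in Lemma~\ref{lem:freeproduct} is trivial.

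\begin{qn}
Is $U$ generated by the elements that have a non-trivial toral power?
\end{qn}

For other torsion-free virtually abelian groups the trivial units need not form a free factor: in $P \times \Z$, the central $\Z$ commutes with every unit.
A weaker property could still be general.
Our method would need a substitute for the tree when the group does not map onto $D_\infty$.

\begin{qn}
Is every finitely generated torsion-free virtually abelian group $G$ a retract of $\Z[G]^\times$?
\end{qn}

\end{document}
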